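\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Jac}{\operatorname{Jac}}
\def\ddt{\frac{d}{dt}}

\begin{document}

\title[Cross curvature flow and a Gauss--Bonnet inequality]
{Cross Curvature Flow and a Sharp Gauss--Bonnet Inequality on
Negatively Curved Three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $k_1,k_2,k_3$ be the principal sectional curvatures of a closed
negatively curved $3$-manifold. Chow and Hamilton showed that
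$\int\sqrt{|k_1k_2k_3|}$ is nondecreasing along the cross curvature
flow, which they conjectured to converge to the hyperbolic metric. We
prove the inequality that their conjecture predicts: for every
negatively curved metric, this integral is at most the hyperbolic
volume. Equality holds exactly when the metric is locally that of a
spacelike hypersurface of Minkowski space. As an application we show
that, along any negatively curved solution that exists for all time, the
normalized curvature converges in $L^1$ to $-1$ on a set that carries
asymptotically all of the curvature.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Curvature integrals and the hyperbolic metric}
A geometric flow that is meant to find a canonical metric usually comes
with a functional that measures its progress. The cross curvature flow,
or (XCF), was designed by Chow and Hamilton \cite{CH} to carry any
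negatively curved metric on a closed $3$-manifold to a hyperbolic one,
and they conjectured that it does so after normalization. On locally
homogeneous manifolds the flow is an ODE, and Cao, Ni, Guckenheimer and
Saloff-Coste have described its behavior in both time directions
\cite{CNS,CS,CGS}. The only closed negatively curved manifolds in that
class are already hyperbolic, so the conjecture lies outside it.

A principal piece of evidence offered in \cite{CH} is that the scale
invariant quantity
$$I(g)=\int_M\sqrt{|k_1k_2k_3|}\;d\mu_g$$
is nondecreasing along the flow. Here $k_1,k_2,k_3$ are the principal
sectional curvatures. As in \cite{BIS}, we call $I(g)$ the Einstein
volume. For a hyperbolic metric it is the volume. The conjecture
therefore predicts that hyperbolic metrics maximize $I$ among all
negatively curved metrics. To our knowledge, it was not known that $I$
is bounded on a given manifold. The main result of this paper confirms
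the prediction.

Throughout, $M$ is a closed, connected, oriented $3$-manifold. If $M$
carries a metric of negative sectional curvature then, by Perelman's
work \cite{KL}, it carries a metric of constant curvature $-1$. By
Mostow rigidity the volume $V_M$ of that metric depends only on $M$.

\begin{theorem}\label{th-main}
Let $g$ be a metric of negative sectional curvature on $M$. Then
$$\int_M\sqrt{|k_1k_2k_3|}\;d\mu_g\le V_M .$$
Equality holds if and only if the universal cover of $(M,g)$ admits an
isometric immersion into Minkowski space $\mathbb R^{3,1}$.
\end{theorem}

\begin{remark}\label{rem-sandwich}
Perelman's work also gives $\Vol\ge V_M$ whenever $\Scal\ge-6$
\cite{AST}. Applying this to the metric with $\Scal=-6$ conformal to
$g$, and using H\"older's inequality, one gets the second inequality in
\begin{equation}\label{sandwich}
\int_M\Big(|k_1k_2k_3|^{1/3}\Big)^{3/2}d\mu_g\;\le\; V_M\;\le\;
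\int_M\Big(\frac{|k_1+k_2+k_3|}{3}\Big)^{3/2}d\mu_g .
\end{equation}
So the topological invariant $V_M$ always lies between the integrals of
the geometric and the arithmetic mean of the curvatures. This is a
three-dimensional substitute for the Gauss--Bonnet formula. For
instance, if $\min|k_i|\ge\theta\max|k_i|$ at each point, then
$V_M\le\int(|\Scal|/6)^{3/2}\le V_M/\theta$.
\end{remark}

The inequality is a special case of a comparison between two unrelated
metrics, whose proof does not use geometrization. We write $\Ent(g_1)$
for the volume entropy of a metric $g_1$, that is, the exponential
growth rate of the volume of balls in the universal cover.

\begin{theorem}\label{th-ent}
Let $g$ be a metric of negative sectional curvature on $M$ and let $g_1$
be any Riemannian metric on $M$. Then
$$I(g)\le \Big(\frac{\Ent(g_1)}{2}\Big)^3\Vol(M,g_1).$$
\end{theorem}

A hyperbolic metric has entropy $2$, so this contains the inequality of
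Theorem \ref{th-main}.

\subsection{The cross curvature tensor}\label{sec-tensor}
Let $P=Rc-\frac12\Scal\, g$ be the Einstein tensor. We use $g$ to view
symmetric tensors as endomorphisms. The tensor $P$ is divergence free,
and for a unit vector $n$ the plane $n^\perp$ has sectional curvature
$-P(n,n)$. The eigenvalues of $P$ are thus $\lambda_i=-k_i$, and $g$ is
negatively curved exactly when $P>0$. In that case we set
$$K=\sqrt{\det P},\qquad A=KP^{-1},\qquad h=KA=(\det P)P^{-1}.$$
Then $I(g)=\int K\,d\mu$, and $h$ is the cross curvature tensor, with
eigenvalues $\lambda_j\lambda_l$, $j<l$.

The tensor $A$ has determinant $K$. Up to sign, it is the only solution
of the Gauss equation of a spacelike hypersurface of $\mathbb R^{3,1}$,
\begin{equation}\label{gauss}
Rm(Y_1,Y_2)Y_3=\langle AY_1,Y_3\rangle AY_2-\langle AY_2,Y_3\rangle AY_1 .
\end{equation}
By the fundamental theorem of hypersurface theory, the immersion in
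Theorem \ref{th-main} exists if and only if $A$ also satisfies the
Codazzi equation. This says that the following function vanishes:
$$\mathcal E=\frac1{4K^{2}}\,P^{ia}P^{jb}P^{kc}
(\nabla_iA_{jk}-\nabla_jA_{ik})(\nabla_aA_{bc}-\nabla_bA_{ac}).$$

\subsection{The flow and its normalization}
In negative curvature, the cross curvature flow is
$$\frac{\partial}{\partial t}g=2h,\qquad g(0)=g_0.\leqno{(+\mbox{XCF})}$$
Short time existence is proved in \cite{Bu}. A hyperbolic metric expands
like $\sqrt{4t}$, so the natural normalization is
$\hat g(t)=g(t)/\sqrt{4t}$. A hat will indicate a quantity computed
from $\hat g$.

\begin{theorem}\label{th-flow}
Let $g(t)$, $t\in[0,T)$, be a negatively curved solution of
{\em (+XCF)} on $M$.
\begin{enumerate}
\item We have $\int_0^T\!\int_MK\mathcal E\,d\mu\,dt\le V_M-I(g_0)$.
\item If $T=\infty$, there are sets $E_t\subset M$ such that, for
$i=1,2,3$ and as $t\to\infty$,
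$$\int_{E_t}|\hat k_i+1|\,d\hat\mu\to0,\qquad
\int_{M\setminus E_t}|\hat k_i|\,d\hat\mu\to0 .$$
The $\hat g(t)$-volume of $E_t$ converges to a number
$I_\infty\in[I(g_0),V_M]$.
\item If $T=\infty$ and
$\liminf_{t\to\infty}\int_M|\widehat{\Scal}|^p\,d\hat\mu<\infty$ for
some $p>3/2$, then $I_\infty=V_M$.
\end{enumerate}
\end{theorem}

Part (2) requires no pinching, curvature bound or injectivity radius
bound. We do not prove the conjecture of Chow and Hamilton itself: long
time existence and smooth convergence remain open.

\subsection{Earlier work and the idea of the proof}
The conjecture is known for metrics close to a hyperbolic one, by Knopf
and Young \cite{KY}. It is also known for metrics induced on spacelike
hypersurfaces of $\mathbb R^{3,1}$, by Andrews, Chen, Fang and McCoy
\cite{ACFM}. Theorem \ref{th-main} identifies this second class with the
set of maximizers of $I$. That these are the metrics at which $I$ is
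stationary under the flow is explained in \cite{BIS}. DeBlois, Knopf and
Young \cite{DKY} obtained long time existence and integral convergence
for a class of symmetric metrics on a solid torus. A proof of the full
conjecture is claimed in the preprint \cite{pre}. The later survey
\cite{BIS} treats the problem as open, and we make no use of that claim.

The closest known inequality is the real Schwarz lemma of Besson,
Courtois and Gallot \cite{BCG1,BCG2}, which gives $\Vol(M,g)\le V_M$
when all sectional curvatures are at most $-1$. In other words,
$\Vol(M,g)\inf|k_i|^{3/2}\le V_M$. Theorem \ref{th-main} replaces the
infimum over all points and planes by the geometric mean of the
curvatures at each point. Connell and Wang \cite{CW} bound the
simplicial volume from below by an integral of Hessians of Busemann
functions, which depend on the metric along entire rays. There is also a
flat analogue of our inequality. Serre \cite{Se} proved that
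$\int\sqrt{\det P}\le\sqrt{\det\int P}$ for positive divergence free
tensors on a flat $3$-torus of unit volume.

We use the barycenter method of \cite{BCG1,BCG2}. In place of distance
functions we use solutions of the Monge--Amp\`ere equation
$\det\nabla^2u=K|\nabla u|^3$, which see the curvature at each point.
The idea of testing a divergence free tensor against a solution of a
Monge--Amp\`ere equation is taken from \cite{Se}. The new step is a
sharp bound on the growth of these solutions. It comes from a divergence
identity which is special to dimension three and is related to formulas
of Reilly \cite{Re} and of Ghomi and Spruck \cite{GS}.

Section \ref{sec-convex} constructs the solutions, Section \ref{sec-ent}
proves Theorem \ref{th-ent}, and Section \ref{sec-flow} treats the
equality case and the flow.

\section{Convex functions on the universal cover}\label{sec-convex}

Let $X$ be the universal cover of the negatively curved manifold
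$(M,g)$, with distance $d$ and base point $o$. We call a smooth function
$v$ on an open subset of $X$ \emph{admissible} if
$$\nabla^2v\ge0\quad\mbox{ and }\quad\det\nabla^2v\ge K|\nabla v|^3 .$$
In $\mathbb H^3$ the function $\cosh d(o,\cdot)$ is admissible, and it
grows like the square root of the volume of balls. The next theorem
produces admissible functions with the same growth in general. We write
$\mathcal K^{(a)}$ for the closed $a$-neighborhood of a set
$\mathcal K$.

\begin{theorem}\label{th-convex}
There is $c_0=c_0(M,g)>0$ with the following property. For every compact
convex set $\mathcal K\supset B(o,2)$, there are an open convex set
$\Omega\supset\mathcal K$, an admissible function $v:\Omega\to[0,1]$
with $v(o)=0$, and a point $z_0\in B(o,1)$ such that
$$|\nabla v(z_0)|\ge
\frac{c_0}{\diam(\mathcal K)\,\Vol(\mathcal K^{(3)})^{1/2}}.$$
\end{theorem}

We prove this after the identity on which it rests.

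\begin{lemma}\label{lem-id}
Let $u$ be a smooth function with $q=|\nabla u|>0$, let $\mathcal C$ be
the cofactor tensor of $\nabla^2u$, and set
$$Z=3q^{-5}\,\mathcal C\nabla u-q^{-3}P\nabla u .$$
Then
\begin{equation}\label{divZ}
\dv Z=2q^{-5}\big(q^2\langle P,\nabla^2u\rangle-3\det\nabla^2u\big).
\end{equation}
If $n=\nabla u/q$ and $S$ is the shape operator of the level sets of
$u$, then
\begin{equation}\label{Zn}
\langle Z,n\rangle=q^{-2}\big(3\det S-P(n,n)\big).
\end{equation}
If $u$ is convex and $\det\nabla^2u=Kq^3$, then $\dv Z\ge0$.
\end{lemma}

\begin{proof}
In an orthonormal frame,
$\mathcal C_{ij}=\frac12\epsilon_{iab}\epsilon_{jcd}u_{ac}u_{bd}$. In
dimension three the Ricci identity reads
$$\epsilon_{iab}\nabla_iu_{ac}=-P_{bm}\epsilon_{cam}u_a ,$$
as one checks in an eigenframe of $P$. Therefore
$$\nabla_i\mathcal C_{ij}=-\epsilon_{jcd}\epsilon_{cam}u_aP_{bm}u_{bd}
=\langle P,\nabla^2u\rangle u_j-P_{jb}u_{ba}u_a .$$
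Put $W=\langle P\nabla u,(\nabla^2u)\nabla u\rangle$. We have
$q\nabla q=(\nabla^2u)\nabla u$,
$\mathcal C\,\nabla^2u=(\det\nabla^2u)\,\mathrm{Id}$ and $\dv P=0$.
Hence
\begin{align*}
\dv(q^{-5}\mathcal C\nabla u)
&=q^{-5}\big(-2\det\nabla^2u+q^2\langle P,\nabla^2u\rangle-W\big),\\
\dv(q^{-3}P\nabla u)&=q^{-5}\big(q^2\langle P,\nabla^2u\rangle-3W\big).
\end{align*}
The term $W$ cancels in $\dv Z$, and (\ref{divZ}) follows. Formula
(\ref{Zn}) holds because $\mathcal C(n,n)=q^2\det S$. Under the last
hypothesis, the arithmetic-geometric mean inequality gives
$$\langle P,\nabla^2u\rangle\ge3(\det P\,\det\nabla^2u)^{1/3}=3Kq ,$$
so the right hand side of (\ref{divZ}) is nonnegative.
\end{proof}

We need two published results. The first concerns the Riemannian
convolution of Greene and Wu \cite{GW1,GW2}, which averages a function
with a smooth kernel over balls of radius $\tau$. Applied to a
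$1$-Lipschitz function, it gives a smooth function that differs from the
original by at most $\tau$. On compact sets, as $\tau\to0$, its gradient
has norm at most $1+o(1)$. If the original function is convex, its
Hessian is at least $-o(1)g$ there.

The second is the solution of the Dirichlet problem by Guan and Li
\cite{GL}; see also \cite{Gu}.

\begin{theorem}[\cite{GL,Gu}]\label{th-guan}
Let $\mathcal A$ be a relatively compact domain with smooth nonempty
boundary, not necessarily convex, in a Riemannian $n$-manifold. Let
$\psi(x,p)$ be smooth and positive, with $\psi^{1/n}$ convex in $p$.
Suppose that $\underline u\in C^\infty(\overline{\mathcal A})$ satisfies
$\nabla^2\underline u>0$ and
$\det\nabla^2\underline u\ge\psi(x,\nabla\underline u)$. Then there is
$u\in C^\infty(\overline{\mathcal A})$ with $\nabla^2u>0$ such that
$$\det\nabla^2u=\psi(x,\nabla u)\ \mbox{ and }\ u\ge\underline u
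\ \mbox{ in }\mathcal A,\qquad
u=\underline u\ \mbox{ on }\partial\mathcal A .$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th-convex}]
Fix $r_0\in(0,1/2]$ such that $P\le r_0^{-2}g$ on $M$, and let
$B=B(o,r_0)$.

{\bf Step 1: The domain.}
Choose $\varepsilon>0$ with $\varepsilon\,d(o,\cdot)^2\le1/4$ on
$\mathcal K$. Let $f_\tau\ge0$ be the convolution of the convex function
$d(\cdot,\mathcal K)$, with $\tau\le1/4$ so small that
$\nabla^2f_\tau\ge-\varepsilon g$ on the convex set $\mathcal K^{(2)}$.
Set
$$f=f_\tau+\varepsilon\,d(o,\cdot)^2,\qquad \Omega=\{f<1\}.$$
Since $\nabla^2d(o,\cdot)^2\ge2g$, we have $\nabla^2f>0$ on
$\mathcal K^{(2)}$. Also
$\m\mathcal K\subset\Omega\subset\mathcal K^{(2)}$, and $f_\tau=0$ on
$B(o,1)$. So $\Omega$ is a smooth strictly convex domain, and $o$ is the
only critical point of $f$ in $\overline\Omega$. The annulus
$\mathcal A=\Omega\setminus\overline B$ equals $\{f_0<f<1\}$, where
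$f_0=\varepsilon r_0^2$.

{\bf Step 2: The equation.}
For $N>0$, let
$\underline u=(e^{Nf}-e^{Nf_0})/(e^N-e^{Nf_0})$. Then
$$\frac{\det\nabla^2\underline u}{|\nabla\underline u|^3}
=\frac{\det(\nabla^2f+N\,df\otimes df)}{|\nabla f|^3}.$$
As $N\to\infty$, this tends to infinity uniformly on
$\overline{\mathcal A}$. Fix $N$ so that it exceeds $K$. Choose
$\varepsilon_0>0$ such that $|\nabla\underline u|\ge\varepsilon_0$ and
$\underline u\ge\varepsilon_0\,d(\cdot,B)$ on $\overline{\mathcal A}$.
Let $\beta$ be a smooth, positive, even, convex function with
$\beta(t)=t$ for $t\ge\varepsilon_0$. Theorem \ref{th-guan}, with
$\psi=K\beta(|p|)^3$, gives a solution $u\ge\underline u$ which equals
$0$ on $\partial B$ and $1$ on $\partial\Omega$.

The function $u$ is convex along each radial segment from $\partial B$
to $\partial\Omega$. Hence $0\le u\le1$, and
\begin{equation}\label{radial}
q=|\nabla u|\ge\frac{u}{d(\cdot,B)}\ge\varepsilon_0
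\quad\mbox{ on }\overline\Omega\setminus\overline B .
\end{equation}
It follows that $\det\nabla^2u=Kq^3$ on $\overline{\mathcal A}$.

{\bf Step 3: The gradient at the inner boundary.}
Both components of $\partial\mathcal A$ are level sets of $u$, and $n$
points away from $o$ on each. Lemma \ref{lem-id} and the divergence
theorem give
\begin{equation}\label{flux}
\int_{\partial B}\frac{3\det S-P(n,n)}{q^2}
\le\int_{\partial\Omega}\frac{3\det S-P(n,n)}{q^2}.
\end{equation}
By comparison with Euclidean space, $\partial B$ has area at least
$4\pi r_0^2$ and satisfies $\det S\ge r_0^{-2}\ge P(n,n)$. So the left
hand side is at least $8\pi/\max_{\partial B}q^2$.

On $\partial\Omega$, (\ref{radial}) gives
$q\ge1/\diam\Omega\ge1/(2\diam\mathcal K)$. The Gauss equation and the
Gauss--Bonnet formula on the sphere $\partial\Omega$ give
$$\int_{\partial\Omega}\det S=4\pi+\int_{\partial\Omega}P(n,n)
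\le4\pi+r_0^{-2}\operatorname{Area}(\partial\Omega).$$
The outward normal exponential map of $\partial\Omega$ is injective and
does not decrease area. Thus
$\operatorname{Area}(\partial\Omega)\le\Vol(\mathcal K^{(3)})$. As
$\Vol(\mathcal K^{(3)})\ge1$, we conclude from (\ref{flux}) that
$$\max_{\partial B}q\ge
\frac{2c_0}{\diam(\mathcal K)\Vol(\mathcal K^{(3)})^{1/2}},$$
with $c_0$ depending only on $r_0$.

{\bf Step 4: Extension across $B$.}
Pick $z_0\in\mathcal A\cap B(o,1)$ with
$q(z_0)\ge\frac12\max_{\partial B}q$. Then $u(z_0)>0$. Let $\chi$ be a
smooth convex function that vanishes near $0$ and satisfies
$0\le\chi'\le1$ and $\chi'(u(z_0))=1$. Define $v=\chi(u)$ on
$\mathcal A$ and $v=0$ on $\overline B$. This function is smooth and
takes values in $[0,1]$. On $\mathcal A$ we have
$\nabla^2v\ge\chi'(u)\nabla^2u$ and $\nabla v=\chi'(u)\nabla u$, so $v$
is admissible. Finally, $|\nabla v(z_0)|=q(z_0)$.
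\end{proof}

\section{The Einstein volume and the entropy}\label{sec-ent}

Theorem \ref{th-ent} is a consequence of the following statement.
Jacobians are taken from $g_1$ to $g$.

\begin{theorem}\label{th-map}
Let $g$ and $g_1$ be as in Theorem \ref{th-ent}, and let
$s>\frac32\Ent(g_1)$. There are smooth maps $G_R:M\to M$, defined for
large $R$ and homotopic to the identity, such that
$$K(G_R(y))\,|\Jac G_R(y)|\le\Big(\frac{s}{3}\Big)^3+o(1)$$
as $R\to\infty$, uniformly in $y\in M$.
\end{theorem}

Indeed, each $G_R$ is surjective, so the area formula gives
$I(g)\le((s/3)^3+o(1))\Vol(M,g_1)$. Letting $R\to\infty$ and then
$s\to\frac32\Ent(g_1)$ proves Theorem \ref{th-ent}. We now prove Theorem
\ref{th-map}.

Let $\Gamma$ be the deck group of $X$. Let $d_1$ be the distance of the
lift of $g_1$, and $B_1(R)$ its ball of radius $R$ about $o$. Put
$|\gamma|=d_1(o,\gamma o)$ and $\delta=\Ent(g_1)$. Geodesic segments
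$[x,y]$, convexity and gradients always refer to $g$. Fix a closed
$g$-ball $D\supset B(o,1)$ centered at $o$ with $\Gamma D=X$. The
letters $c,C$ denote positive constants that depend only on $g,g_1,D$
and $s$.

The number of $\gamma$ with $|\gamma|\le R$ is $e^{\delta R+o(R)}$. In
particular $\sum e^{-s|\gamma|}<\infty$. Minimizing $g_1$-geodesics are
uniform quasi-geodesics for $g$, so the Morse lemma
\cite[III.H.1.7]{BH} gives
\begin{equation}\label{morse}
d_1(x,z)+d_1(z,y)\le d_1(x,y)+c\quad\mbox{ for all }z\in[x,y].
\end{equation}
Since triangles in $X$ are uniformly thin, (\ref{morse}) shows that the
balls $B_1(R)$ are uniformly quasiconvex. In pinched negative curvature,
the convex hull of a quasiconvex set lies in a neighborhood of that set
whose size depends only on the quasiconvexity constant and the pinching
\cite[Proposition 2.5.4]{Bo}. So the closed convex hull $\mathcal K$ of
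$B_1(R+\sqrt R)$ is contained in $B_1(R+\sqrt R+c)$.

For large $R$, apply Theorem \ref{th-convex} to this $\mathcal K$. We
obtain $\Omega$, $v$ and $z_0\in D$ with
\begin{equation}\label{mu}
m_R:=|\nabla v(z_0)|\ge e^{-\delta R/2-o(R)}.
\end{equation}
On the other hand,
$$\eta_R:=\sum_{||\gamma|-R|\le\sqrt R/2}e^{-s|\gamma|}
\le e^{(\delta-s)R+o(R)}.$$
The hypothesis $s>\frac32\delta$ is exactly what gives
\begin{equation}\label{small}
\eta_R=o(m_R).
\end{equation}

We will use repeatedly the convexity inequality
\begin{equation}\label{tangent}
v(x)\ge v(z)+\langle\nabla v(z),\exp_z^{-1}x\rangle,
\qquad x,z\in\Omega .
\end{equation}
Since $0\le v\le1$, it shows that $|\nabla v|\le1$ at distance more than
$1$ from $\partial\Omega$. For $|\gamma|\le R+\sqrt R/2$, set
$$a_\gamma=\max_{\gamma D}v,\qquad b_\gamma=\max_{\gamma D}|\nabla v| .$$
These numbers are at most $1$ when $R$ is large. Let
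$$\mathsf a=\sum_{|\gamma|\le R}e^{-s|\gamma|}a_\gamma,\qquad
\mathsf b=\sum_{|\gamma|\le R}e^{-s|\gamma|}b_\gamma .$$
Note that $\mathsf b\ge m_R$.

\begin{lemma}\label{lem-hardy}
We have $\mathsf a\le C\mathsf b$.
\end{lemma}

\begin{proof}
Let $N$ be a large number. Given $\gamma$ with $|\gamma|\le R$, choose
$z\in\gamma D$ with $v(z)=a_\gamma$. If $d(o,z)\le N$, then
(\ref{tangent}) and $v(o)=0$ give $a_\gamma\le Nb_\gamma$.

Otherwise, let $z'\in[o,z]$ be the point at distance $N$ from $z$, and
choose $\gamma'$ with $z'\in\gamma'D$. Write $\gamma=\gamma'\sigma$.
Then $|\sigma|\ge N/c-c$, and (\ref{morse}) gives
$|\gamma|\ge|\gamma'|+|\sigma|-c$. In particular $|\gamma'|\le R$ when
$N$ is large. By (\ref{tangent}), $a_\gamma\le a_{\gamma'}+Nb_\gamma$.

The pair $(\gamma',\sigma)$ determines $\gamma$, so summation yields
$$\mathsf a\le N\mathsf b
+e^{sc}\,\mathsf a\sum_{|\sigma|\ge N/c-c}e^{-s|\sigma|}.$$
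We can fix $N$, independently of $R$, so that the last term is at most
$\mathsf a/2$.
\end{proof}

\begin{lemma}\label{lem-dir}
There is a finite set $F\subset\Gamma$ such that, for all $x\in X$,
$z\in D$ and unit vectors $e\in T_zX$, some $\sigma\in F$ satisfies
$$\langle e,\exp_z^{-1}(\sigma x)\rangle\ge\tfrac12\,d(z,\sigma x)\ge1 .$$
\end{lemma}

\begin{proof}
Let $\overline X=X\cup\partial X$ be the visual compactification. The
points of $\overline X$ that lie at distance more than $2$ from $z$, and
are seen from $z$ at an angle less than $\pi/3$ from $e$, form an open
set that meets $\partial X$. The group $\Gamma$ is cocompact and acts
minimally on $\partial X$, so every orbit in $\overline X$ meets this
set. For fixed $\sigma$, the condition that $\sigma x$ lie in it is open
in $(x,z,e)$. These triples, with $x\in\overline X$, form a compact
space, so finitely many $\sigma$ suffice.
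\end{proof}

By convolution, choose a smooth function $\varphi$ on $X$ with
$|\varphi-d_1(o,\cdot)|\le1$ and $|d\varphi|_{g_1}\le1+1/R$. Fix a
smooth cutoff $\zeta:\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,0]$
and to $0$ on $[1,\infty)$. Set $w=e^{-s\varphi}\zeta(\varphi-R)$, and
define
$$U(x,y)=\sum_{\gamma\in\Gamma}w(\gamma y)\,v(\gamma x),\qquad
\mathcal M(x,y)=\sum_{\gamma\in\Gamma}w(\gamma y)\,|\nabla v|(\gamma x).$$
Terms with $w(\gamma y)=0$ are omitted. For any fixed $L$ and all large
$R$, the function $U$ is well defined and smooth near
$\{d(x,y)\le L\}$. Indeed, $w(\gamma y)\ne0$ forces
$\gamma x\in B_1(R+\sqrt R/2)$. Both $U$ and $\mathcal M$ are invariant
under the diagonal action of $\Gamma$, and $U$ is convex in $x$.

\begin{lemma}\label{lem-coercive}
There are constants $L,c_1>0$ such that, for all large $R$,
\begin{enumerate}
\item $U(x,y)>U(y,y)$ whenever $d(x,y)=L$;
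\item $\mathcal M(x,y)\ge c_1m_R$ whenever $d(x,y)\le L$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance we may assume that $y\in D$. The constants $c,C$ below do
not depend on $L$. Lemma \ref{lem-hardy} and (\ref{small}) give
\begin{equation}\label{upper}
U(y,y)\le C(\mathsf a+\eta_R)\le C'\mathsf b .
\end{equation}

Now let $d(x,y)=L$. Take $\gamma$ with $|\gamma|\le R-\sqrt R/2$ and
$b_\gamma>0$, and choose $z\in\gamma D$ with $|\nabla v(z)|=b_\gamma$.
Apply Lemma \ref{lem-dir} at the point $\gamma^{-1}z$, with $e$ the
direction of $\gamma^{-1}_*\nabla v(z)$. Together with (\ref{tangent}),
it gives $\sigma\in F$ such that
$$v(\gamma\sigma x)\ge\tfrac12\,d(\gamma^{-1}z,\sigma x)\,b_\gamma
\ge\tfrac12(L-c)\,b_\gamma .$$
Moreover, $w(\gamma\sigma y)\ge C^{-1}e^{-s|\gamma|}$. Each element of
$\Gamma$ has the form $\gamma\sigma$ in at most $\#F$ ways, and all
terms of $U$ are nonnegative. For $L>c$, it follows that
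$$U(x,y)\ge C^{-1}(L-c)(\mathsf b-\eta_R)\ge(2C)^{-1}(L-c)\,\mathsf b .$$
Comparing with (\ref{upper}), we can fix $L$ so that (1) holds.

For (2), apply Lemma \ref{lem-dir} at $z_0$, in the direction of
$\nabla v(z_0)$. We find $\sigma\in F$ with $v(\sigma x)\ge m_R$. Since
$v(o)=0$, inequality (\ref{tangent}) gives
$$|\nabla v|(\sigma x)\ge\frac{m_R}{d(o,\sigma x)}\ge\frac{m_R}{L+c}.$$
As $w(\sigma y)\ge C^{-1}$, this one term proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-map}]
Write $v_\gamma=v\circ\gamma$ and $w_\gamma=w\circ\gamma$. The function
$K$ is $\Gamma$-invariant, so each $v_\gamma$ is admissible. Minkowski's
inequality states that $\det^{1/3}$ is superadditive on nonnegative
symmetric $3\times3$ matrices. For $d(x,y)\le L$, it gives
\begin{equation}\label{hess}
\big(\det\nabla_x^2U\big)^{1/3}
\ge\sum_\gamma w_\gamma(y)\big(\det\nabla^2v_\gamma(x)\big)^{1/3}
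\ge K(x)^{1/3}\mathcal M(x,y).
\end{equation}
By Lemma \ref{lem-coercive}, $U(\cdot,y)$ therefore has positive
definite Hessian on $\overline B(y,L)$, and has a unique minimum point
$G(y)$ in the interior of this ball. It is the solution $x$ of
$$\sum_\gamma w_\gamma(y)\,dv_\gamma(x)=0 .$$
The map $G$ is $\Gamma$-equivariant, and it is smooth by the implicit
function theorem. It descends to a map $G_R$ of $M$, which is homotopic
to the identity along geodesics.

Differentiating the equation at $x=G(y)$, we get
$$\nabla_x^2U\circ dG=-\sum_\gamma dv_\gamma(x)\otimes dw_\gamma(y).$$
The sum of the singular values of the right hand side is at most
$\sum_\gamma|dv_\gamma|_g\,|dw_\gamma|_{g_1}$. To estimate this, we may
again assume that $y\in D$. The derivative of the cutoff contributes
only when $||\gamma|-R|\le c$, and for those terms $|dv_\gamma|\le1$.
Hence
$$\sum_\gamma|dv_\gamma|_g\,|dw_\gamma|_{g_1}
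\le s(1+1/R)\,\mathcal M+C\eta_R=(s+o(1))\,\mathcal M ,$$
by (\ref{small}) and Lemma \ref{lem-coercive}(2). The product of three
singular values is at most the cube of their mean, so
$$\det\nabla_x^2U\cdot|\Jac G|\le\Big(\frac{s+o(1)}3\Big)^3\mathcal M^3 .$$
Combining this with (\ref{hess}) and cancelling $\mathcal M^3$ finishes
the proof.
\end{proof}

\section{The cross curvature flow in negative curvature}\label{sec-flow}

We first put a computation of Chow and Hamilton in the form we need.
Write $H=\tr h$ and $\Box=P^{ij}\nabla_i\nabla_j=\dv(P\nabla\,\cdot)$,
and let $|\nabla f|_P^2=P(\nabla f,\nabla f)$.

\begin{lemma}\label{lem-evol}
At any time at which $\partial_tg=2h$, we have
$$\partial_tK=\Box K+K\mathcal E-HK,\qquad\partial_t\,d\mu=H\,d\mu,$$
and
$$\ddt I=\int_MK\mathcal E\,d\mu,\qquad
\ddt\int_M\tr P\,d\mu=3\int_MK^2\,d\mu .$$
\end{lemma}

\begin{proof}
It is shown in \cite{CH} that
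$$\partial_tP^{ij}=\nabla_k\nabla_l(P^{kl}P^{ij}-P^{ik}P^{jl})
-(\det P)g^{ij}-HP^{ij}.$$
Taking the trace and integrating gives the last formula of the lemma.
Commuting derivatives and using $\dv P=0$ turns the equation into
$$\partial_tP^{ij}=\Box P^{ij}-\nabla_lP^{ik}\nabla_kP^{jl}
-4(\det P)g^{ij}.$$
At a given point, choose a basis in which $P^{ij}=\delta^{ij}$, and put
$\xi_{ijk}=\nabla_iP^{jk}-\nabla_jP^{ik}$. We obtain
$$\partial_t\log\det P=\Box\log\det P+\tfrac12\sum\xi_{ijk}^2-2H .$$
With $\kappa_i=\nabla_i\log K$, we have $\sum_j\xi_{ijj}=2\kappa_i$ and
$$\nabla_iA_{jk}-\nabla_jA_{ik}
=K(\kappa_i\delta_{jk}-\kappa_j\delta_{ik}-\xi_{ijk}).$$
Squaring gives $\sum\xi_{ijk}^2=4\mathcal E+4|\nabla\log K|_P^2$, and
the equation for $K$ follows. The formula for $d\mu$ is standard, and
the formula for $I$ follows by integration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
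The inequality is Theorem \ref{th-ent} with $g_1$ hyperbolic. Suppose
that $I(g)=V_M$. For small $|t|$, the metric $g+2th$ is negatively
curved, so $I(g+2th)$ has a maximum at $t=0$. Lemma \ref{lem-evol} gives
$\mathcal E\equiv0$. The immersion then exists, by Section
\ref{sec-tensor}.

Conversely, if the immersion exists, then $A$ is a Codazzi tensor. The
metric $g'=g(A\,\cdot,A\,\cdot)$ then has Levi-Civita connection
$A^{-1}\circ\nabla\circ A$. By (\ref{gauss}), it has constant curvature
$-1$. Its volume is $\int\det A\,d\mu=I(g)$, so $I(g)=V_M$.
\end{proof}

\begin{remark}
The maximizers form an infinite dimensional family modulo isometries.
Let $g_*$ be hyperbolic and let $\phi$ be any function such that
$Q=\phi\,\mathrm{Id}-\nabla^2\phi$ is positive definite. Then
$g_*(Q\,\cdot,Q\,\cdot)$ is a maximizer, with $A=Q^{-1}$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th-flow}]
Part (1) follows from Lemma \ref{lem-evol} and Theorem \ref{th-main}.
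From now on $T=\infty$. Then $I(t)=I(g(t))$ is nondecreasing and
converges to a limit $I_\infty\le V_M$.

{\bf Step 1: An evolution formula.}
Set
$$r=K^{-1/3},\qquad d\nu=K\,d\mu,\qquad \rho=(4t)^{1/4},\qquad
\Theta=H-3K^{4/3}.$$
We have $\Theta\ge0$, by the arithmetic-geometric mean inequality. For a
smooth function $\phi(r,t)$, Lemma \ref{lem-evol} and an integration by
parts give
\begin{equation}\label{phi}
\begin{split}
\ddt\int\phi\,d\nu=\int\Big\{&\phi_t+r^{-3}\phi_r+\phi\,\mathcal E
-\tfrac19r^2\phi_{rr}|\nabla\log K|_P^2\\
&+r\phi_r\Big(\tfrac13\Theta+\tfrac29|\nabla\log K|_P^2
-\tfrac13\mathcal E\Big)\Big\}\,d\nu .
\end{split}
\end{equation}
Taking $\phi=r$, we recover the second monotone quantity of \cite{CH}.
Namely, $J=\int(\frac13\tr P-K^{2/3})\,d\mu\ge0$ satisfies
$$-\ddt J=\int r\Big(\tfrac13\Theta+\tfrac29|\nabla\log K|_P^2
+\tfrac23\mathcal E\Big)d\nu\ge0 .$$

{\bf Step 2: The size of the curvature.}
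For $t\ge1$, take $\phi=(1+(r-\rho)^2)^{1/2}$ in (\ref{phi}). Since
$d\rho/dt=\rho^{-3}$, we have
$$\phi_t+r^{-3}\phi_r=(r^{-3}-\rho^{-3})\,\phi_r\le0 .$$
Also $\phi_{rr}\ge0$, $|\phi_r|\le1$ and $\phi\le1+\rho+r$. Therefore
$$\ddt\int\phi\,d\nu\le-2\ddt J+(1+\rho)\ddt I .$$
The first term on the right is integrable in time. Because $I$ is
bounded and nondecreasing, $\int_1^t(1+\rho)\,dI=o(\rho(t))$. It follows
that
\begin{equation}\label{size}
\int|K^{2/3}-\rho K|\,d\mu=\int|r-\rho|\,d\nu=o(\rho).
\end{equation}
In particular,
$\int\tr P\,d\mu=3J+3\int r\,d\nu=O(\rho)$.

{\bf Step 3: The pinching.}
With $x_i=\lambda_i^{1/3}$, we have
$$\tr P-3K^{2/3}=\tfrac12(x_1+x_2+x_3)\sum_{i<j}(x_i-x_j)^2 .$$
We also have $|\lambda_i-\lambda_j|\le(x_1+x_2+x_3)^2|x_i-x_j|$ and
$(x_1+x_2+x_3)^3\le9\tr P$. Hence
$$(\lambda_i-\lambda_j)^2\le18\,\tr P\,(\tr P-3K^{2/3}).$$
The number $K^{2/3}$ lies between the smallest and the largest
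$\lambda_j$. The Cauchy--Schwarz inequality and $J\le J(0)$ now give
\begin{equation}\label{pinch}
\int|\lambda_i-K^{2/3}|\,d\mu=O(\rho^{1/2}).
\end{equation}

{\bf Step 4: Conclusion.}
For $\hat g=\rho^{-2}g$, we have $\hat\lambda_i=\rho^2\lambda_i$,
$\hat K=\rho^3K$ and $d\hat\mu=\rho^{-3}d\mu$. So (\ref{size}) and
(\ref{pinch}) imply that
$$\int|\hat K^{2/3}-\hat K|\,d\hat\mu\to0,\qquad
\int|\hat\lambda_i-\hat K|\,d\hat\mu\to0 .$$
Let $E_t=\{\hat K\ge1/2\}$. Up to a universal constant,
$|\hat K^{2/3}-\hat K|$ bounds $|\hat K-1|$ on $E_t$ and bounds $\hat K$
on its complement. This proves the two limits in (2). It also shows that
$\hat\mu(E_t)=\int\hat K\,d\hat\mu+o(1)$, which tends to $I_\infty$.

For (3), let $a=\frac13\tr\hat P=|\widehat{\Scal}|/6$. Then
$\int(a-\hat K^{2/3})\,d\hat\mu=J/\rho$ and
$a^{3/2}-\hat K\le\frac32a^{1/2}(a-\hat K^{2/3})$. Split $M$ according
to whether $a\le N$ or $a>N$. The second inequality in (\ref{sandwich})
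gives, for every $N>0$,
$$V_M\le\int a^{3/2}d\hat\mu\le I(t)
+\tfrac32N^{1/2}\frac{J(0)}{\rho}
+\tfrac32N^{3/2-p}\int a^p\,d\hat\mu .$$
Let $t\to\infty$ along a sequence on which the last integral is bounded,
and then let $N\to\infty$. We obtain $V_M\le I_\infty$.
\end{proof}

\begin{thebibliography}{ACFM15}

\bibitem[AST07]{AST}
I.~Agol, P.~Storm and W.~Thurston, \emph{Lower bounds on volumes of
hyperbolic Haken 3-manifolds}, J. Amer. Math. Soc. 20 (2007),
1053--1077.

\bibitem[ACFM15]{ACFM}
B.~Andrews, X.~Chen, H.~Fang and J.~McCoy, \emph{Expansion of co-compact
convex spacelike hypersurfaces in Minkowski space by their curvature},
Indiana Univ. Math. J. 64 (2015), 635--662.

\bibitem[arX16]{pre}
\emph{Long time existence of the cross curvature flow in 3-manifolds
with negative sectional curvature}, preprint, arXiv:1608.06599.

\bibitem[BCG95]{BCG1}
G.~Besson, G.~Courtois and S.~Gallot, \emph{Entropies et rigidit\'es des
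espaces localement sym\'etriques de courbure strictement n\'egative},
Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem[BCG99]{BCG2}
G.~Besson, G.~Courtois and S.~Gallot, \emph{Lemme de Schwarz r\'eel et
applications g\'eom\'etriques}, Acta Math. 183 (1999), 145--169.

\bibitem[Bow95]{Bo}
B.~Bowditch, \emph{Geometrical finiteness with variable negative
curvature}, Duke Math. J. 77 (1995), 229--274.

\bibitem[BH99]{BH}
M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive
curvature}, Springer, 1999.

\bibitem[BIS19]{BIS}
P.~Bryan, M.~N. Ivaki and J.~Scheuer, \emph{Negatively curved
three-manifolds, hyperbolic metrics, isometric embeddings in Minkowski
space and the cross curvature flow}, arXiv:1906.02381.

\bibitem[Buc06]{Bu}
J.~Buckland, \emph{Short-time existence of solutions to the cross
curvature flow on 3-manifolds}, Proc. Amer. Math. Soc. 134 (2006),
1803--1807.

\bibitem[CGSC09]{CGS}
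X.~Cao, J.~Guckenheimer and L.~Saloff-Coste, \emph{The backward behavior
of the Ricci and cross curvature flows on $SL(2,\mathbb R)$},
arXiv:0906.4157.

\bibitem[CNSC08]{CNS}
X.~Cao, Y.~Ni and L.~Saloff-Coste, \emph{Cross curvature flow on locally
homogenous three-manifolds (I)}, arXiv:0708.1922.

\bibitem[CSC08]{CS}
X.~Cao and L.~Saloff-Coste, \emph{Cross curvature flow on locally
homogeneous three-manifolds (II)}, arXiv:0805.3380.

\bibitem[CH04]{CH}
B.~Chow and R.~S. Hamilton, \emph{The cross curvature flow of
3-manifolds with negative sectional curvature}, Turkish J. Math. 28
(2004), 1--10.

\bibitem[CW19]{CW}
C.~Connell and S.~Wang, \emph{Positivity of simplicial volume for
nonpositively curved manifolds with a Ricci-type curvature condition},
Groups Geom. Dyn. 13 (2019), 1007--1034.

\bibitem[DKY10]{DKY}
J.~DeBlois, D.~Knopf and A.~Young, \emph{Cross curvature flow on a
negatively curved solid torus}, Algebr. Geom. Topol. 10 (2010),
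343--372.

\bibitem[GS22]{GS}
M.~Ghomi and J.~Spruck, \emph{Total curvature and the isoperimetric
inequality in Cartan--Hadamard manifolds}, J. Geom. Anal. 32 (2022),
Paper No.~50.

\bibitem[GW73]{GW1}
R.~E. Greene and H.~Wu, \emph{On the subharmonicity and
plurisubharmonicity of geodesically convex functions}, Indiana Univ.
Math. J. 22 (1973), 641--653.

\bibitem[GW79]{GW2}
R.~E. Greene and H.~Wu, \emph{$C^\infty$ approximations of convex,
subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm.
Sup. 12 (1979), 47--84.

\bibitem[Gua98]{Gu}
B.~Guan, \emph{The Dirichlet problem for Monge--Amp\`ere equations in
non-convex domains and spacelike hypersurfaces of constant Gauss
curvature}, Trans. Amer. Math. Soc. 350 (1998), 4955--4971.

\bibitem[GL96]{GL}
B.~Guan and Y.~Y. Li, \emph{Monge--Amp\`ere equations on Riemannian
manifolds}, J. Differential Equations 132 (1996), 126--139.

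\bibitem[KL08]{KL}
B.~Kleiner and J.~Lott, \emph{Notes on Perelman's papers}, Geom. Topol.
12 (2008), 2587--2855.

\bibitem[KY09]{KY}
D.~Knopf and A.~Young, \emph{Asymptotic stability of the cross curvature
flow at a hyperbolic metric}, Proc. Amer. Math. Soc. 137 (2009),
699--709.

\bibitem[Rei73]{Re}
R.~C. Reilly, \emph{On the Hessian of a function and the curvatures of
its graph}, Michigan Math. J. 20 (1973), 373--383.

\bibitem[Ser18]{Se}
D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid
dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018),
1209--1234.

\end{thebibliography}

\end{document}
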